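\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\e{\epsilon}
\def\g{\gamma}
\def\l{\lambda}
\def\p{\partial}
\def\db{\bar\partial}
\def\ti{\tilde}
\def\li{\langle}
\def\ri{\rangle}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\I{{\rm I}}
\def\rd{\,{\rm d}}
\def\cb{\mathcal{B}}
\def\cc{\mathcal{C}}
\def\cm{\mathcal{M}}
\def\cn{\mathcal{N}}
\def\cs{\mathcal{S}}
\def\ct{\mathcal{T}}
\def\cx{\mathcal{X}}
\def\hg{\hat{\mathcal{G}}}
\def\fa{\mathfrak{a}}
\def\fg{\mathfrak{g}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\Re{\operatorname{Re}}
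\def\Im{\operatorname{Im}}
\def\ad{\operatorname{ad}}
\def\Ad{\operatorname{Ad}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Global existence and blow-up]{Global existence and blow-up for isotropic curve flows and Drinfeld--Sokolov hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Give $\R^{2n+1}$ a non-degenerate symmetric form $\li\,,\ri$ of index $n$, and call the result $\R^{n+1,n}$. A curve $\g$ in this space is \emph{isotropic} when $\g,\g_x,\ldots,\g_x^{(2n)}$ is everywhere a basis whose first $n$ vectors span an isotropic subspace. Write $\cm_{n+1,n}$ for the set of isotropic curves with $\li\g_x^{(n)},\g_x^{(n)}\ri=1$. Terng and Wu \cite{TW} attached to such a curve a complete system of invariants $u=(u_1,\ldots,u_n)$, its \emph{isotropic curvature}. They found two sequences of flows on $\cm_{n+1,n}$, of \emph{B-type} and \emph{A-type}, under which $u$ evolves by the $\hat B_n^{(1)}$-KdV and $\hat A_{2n}^{(2)}$-KdV hierarchies. For $n\geq 2$ the third flows are
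\begin{align}
\g_t&=\g_{xxx}-\tfrac{3}{n}u_1\g_x, \label{B3}\\
\g_t&=\g_{xxx}-\tfrac{6}{2n+1}u_1\g_x-\tfrac{3}{2n+1}(u_1)_x\g. \label{A3}
\end{align}
Their results on the Cauchy problem \cite[Theorems 5.6, 5.7]{TW} take a solution of the curvature equation as given. This leaves open whether a closed isotropic curve can be evolved at all, and for how long.

The same question arises for all the KdV hierarchies of Drinfeld and Sokolov \cite{DS}. There is one for each affine Cartan matrix $(a_{ij})_{0\leq i,j\leq n}$, $a_{ij}=\a_j(\a_i^\vee)$, with a marked vertex. We give the marked vertex the label $0$, and we work with the split real form, as in \cite{TW}. Call the marked vertex \emph{even} if $a_{j0}$ is even for every $j$. The tables of affine diagrams show that this happens in exactly three cases:
\begin{enumerate}
\item[(E1)] $C_n^{(1)}$, $n\geq 1$, with an end vertex marked (here $C_1^{(1)}=A_1^{(1)}$ and $C_2^{(1)}=B_2^{(1)}$);
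\item[(E2)] $A_{2n}^{(2)}$, $n\geq 1$, with the longest simple root marked;
\item[(E3)] $A_{2n-1}^{(2)}$, $n\geq 2$, with the long simple root marked (here $A_3^{(2)}=D_3^{(2)}$).
\end{enumerate}

Let $C_b^\infty$ be the space of smooth functions on $\R$ that are bounded together with each of their derivatives. Our results are the following.
\begin{enumerate}
\item[(a)] Every flow of every Drinfeld--Sokolov KdV hierarchy is locally well-posed in $C_b^\infty$. Periodic, almost periodic and Schwartz data keep these properties (Theorem \ref{local}).
\item[(b)] If the marked vertex is even, all these solutions exist for all $t\in\R$ (Theorem \ref{global}).
\item[(c)] If the marked vertex is not even, every flow other than translation has solutions that blow up in finite time. Their initial data can be taken periodic, or compactly supported (Theorem \ref{blowup}).
\item[(d)] A smooth closed isotropic curve evolves for all time under each flow of A-type, and under each flow of B-type when $n\leq 2$. When $n\geq 3$, each flow of B-type other than translation develops a singularity from some smooth closed curve (Theorem \ref{curves}).
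\end{enumerate}

So the parity of one column of the Cartan matrix decides global existence. For instance, \eqref{B3} and \eqref{A3} fall on opposite sides when $n\geq 3$. So do the Sawada--Kotera and Kaup--Kupershmidt equations, which belong to the two vertices of $A_2^{(2)}$.

Much is known for the KdV hierarchy $A_1^{(1)}$. Klaus, Koch and Liu \cite{KKL} treat rough data. Kotani \cite{Ko} and Zhang \cite{Zh} obtain global solutions for smooth bounded data, and some unbounded data are allowed in \cite{KKZ}. For Lax operators of higher order, the work we know of on whole hierarchies concerns decaying or special data. Beals, Deift and Tomei \cite{BDT} solve the inverse scattering problem for generic self-adjoint operators with Schwartz coefficients (see also \cite{DZ}), so (b) is not new for such data in cases (E1) and (E2). Decaying solutions of the two fifth order $A_2^{(2)}$ equations are studied in \cite{WZ}. Blow-up for equations of Boussinesq type goes back to \cite{KL}. We are not aware of an earlier general form of (a), or of the classification (b), (c).

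Several ingredients are borrowed. Cutting thin cusps out of the spectral plane is Kotani's idea \cite{Ko}. The inverse problem is solved by $\db$-dressing \cite{ZM}, and B\"acklund transformations come from loop group factorization \cite{TU}. We use no conserved quantity. The proof of (b) is local in $x$: a Lagrange identity bounds the inverse problem between two points by its values at those points. The proof of (c) rests on the fact that the corresponding integrand changes sign when the vertex is not even.

Section \ref{sDS} sets up the hierarchies. Sections \ref{sdirect} and \ref{sinverse} contain the direct and the inverse problem. Results (a), (b), (c), (d) are proved in sections \ref{slocal}, \ref{sglobal}, \ref{sblow}, \ref{scurves} respectively.

\section{The Drinfeld--Sokolov KdV hierarchies}\label{sDS}

This section fixes notation, recalls the flows, and proves that they are all dispersive.

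We use the following facts from \cite[Chapter 8 and Proposition 14.3]{Kac}. The real Lie algebra generated by the Chevalley generators $e_i,f_i$, taken modulo its center, is the algebra $\hg$ of all $X\in\fg[\l,\l^{-1}]$ satisfying the \emph{reality conditions}
\begin{equation}\label{real}
X(e^{2\pi i/\kappa}\l)=\sigma (X(\l)),\qquad X(\bar\l)=\overline{X(\l)}.
\end{equation}
Here $\fg$ is a complex simple Lie algebra, $\sigma$ is an automorphism of order $\kappa$, and the bar is a conjugation of $\fg$. The generators $e_i,f_i$ are constant for $i\geq1$, while $e_0=\l\b$ with $\b\in\fg$, and $f_0\in\l^{-1}\fg$. (Kac works over $\C$. The conjugation fixing the generators changes multiplication by $\l^\kappa$ only by a unimodular factor, which is removed by rescaling $\l$.) Let $G\subset SL(r,\C)$ be a connected irreducible group with Lie algebra $\fg$ to which $\sigma$ and the conjugation extend, for example the adjoint group. Then \eqref{real} makes sense for $G$-valued maps.

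Let $\ct$ be the real span of the $\a_i^\vee=[e_i,f_i]$. Let $\cn$ be the real algebra generated by $f_1,\ldots,f_n$, and put $N=\exp\cn$, $\cb=\ct\oplus\cn$, and
$$b=e_1+\cdots+e_n,\qquad J=b+e_0,\qquad \Lambda=J(1).$$
The element $\Lambda$ is regular semisimple. Its centralizer in $\fg$ is denoted by $\fa$. If $\cs$ is the centralizer of $J$ in $\hg$, then $\cs$ is abelian and $\hg=\cs\oplus[J,\hg]$.

The word \emph{degree} refers to the grading $\deg e_i=1$, $\deg f_i=-1$. Evaluation at $\l=1$ turns it into the eigenspace decomposition of an automorphism $\vartheta$ of $\fg$. This automorphism has finite order $h$, its fixed algebra is $\ct\otimes\C$, and $\vartheta\Lambda=e^{2\pi i/h}\Lambda$. Choose $\rho\in\ct$ with $\a_i(\rho)=1$ for $i\geq 1$, so that $\a_0(\rho)=1-h/\kappa$. Given a branch of $\log\l$, put
$$z=\l^{\kappa/h},\qquad X^\natural=z^{\rho}Xz^{-\rho}.$$
If $X\in\hg$ has degree $k$, then $X(\l)^\natural=z^kX(1)$. In particular $J^\natural=z\Lambda$.

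\begin{lem}\label{disp}
Let $X\in\cs$ have degree $k\in\Z$. There is a constant $c$ such that, for all roots $\a$ of $(\fg,\fa)$ and all $z\neq0$,
$$|\Re\a(X^\natural)|\leq c\,|z|^{k-1}\,|\Re\a(z\Lambda)|.$$
\end{lem}

\begin{proof}
The algebra $\fa$ is $\vartheta$-invariant and meets $\ct\otimes\C$ trivially, so $\ct\subset\fa^\perp$ for the Killing form. The operator $S=(\ad\Lambda)^{-k}\ad X(1)$ on $\fa^\perp$ is real and commutes with $\vartheta$. Hence it preserves $\ct$. Its transpose is $(-1)^{k+1}S$, and the Killing form is positive definite on $\ct$. So the eigenvalues of $S$ on $\ct\otimes\C$ lie in $i^{k-1}\R$.

Let $X_\a$ be a root vector. The vectors $\vartheta^jX_\a$, $0\leq j<h$, are eigenvectors of $\ad\Lambda$ with distinct eigenvalues. So their sum is a non-zero element of $\ct\otimes\C$. It is an eigenvector of $S$ with eigenvalue $\a(X(1))/\a(\Lambda)^k$. Writing $\a(z\Lambda)=i\zeta$, we conclude that $\a(X^\natural)$ is a fixed real multiple of $i\zeta^k$. Now use $|\Im\zeta^k|\leq|k|\,|\zeta|^{k-1}|\Im\zeta|$.
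\end{proof}

A \emph{negative series} is a formal sum of elements of $\hg$ of degrees $-1,-2,\ldots$. It is also a power series in $\l^{-1}$ with constant term in $\cn$. For a smooth $\cb$-valued function $q$, set $L_q=\p_x+J+q$. By \cite[\S6]{DS} there are unique negative series $\hat Y$, with terms in $[J,\hg]$, and $\hat\Theta$, with terms in $\cs$, such that $\hat U=\exp\hat Y$ satisfies
\begin{equation}\label{formal}
\hat U^{-1}L_q\hat U=\p_x+J+\hat\Theta .
\end{equation}
Their terms are differential polynomials of $q$ that vanish at $q=0$.

Fix a non-zero $J_m\in\cs$ of degree $m\geq1$, and put $R_m(q)=\hat UJ_m\hat U^{-1}$. Suppose $T$ is the exponential of a negative series and $T^{-1}L_qT-\p_x$ commutes with $J$. Factor $T$ according to $\hg=[J,\hg]\oplus\cs$ and use the uniqueness in \eqref{formal}. This gives
\begin{equation}\label{Rm}
R_m(q)=TJ_mT^{-1}.
\end{equation}

Fix a graded complement $V$ of $[b,\cn]$ in $\cb$. Again by \cite[\S6]{DS}, each $L_q$ is conjugate by a unique $N$-valued function to an operator $L_u$ with $u$ in $V$, and both $u$ and the conjugating function are differential polynomials of $q$. Let the subscript $+$ denote the polynomial part in $\l$. For $V$-valued $u$ there is a unique $\cn$-valued $\eta$ such that $B(u)=R_m(u)_+-\eta$ satisfies $[L_u,B(u)]\in V$, and $\eta$ is a differential polynomial of $u$. The flow defined by $J_m$ is
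\begin{equation}\label{flow}
u_t=[\p_x+J+u,\,B(u)].
\end{equation}
For $m=1$ it is translation in $x$.

\begin{defn}
A \emph{solution} on an interval $I$ is a smooth $u:\R\times I\to V$ satisfying \eqref{flow} such that each $\p_x^ku$, $k\geq0$, is bounded on $\R\times I'$ for all compact $I'\subset I$.
\end{defn}

\begin{eg}\label{TWeg} {\bf The $\hat B_n^{(1)}$-KdV and $\hat A_{2n}^{(2)}$-KdV hierarchies}

In \cite[\S4]{TW} the constant loops form $o(n+1,n)$, $\cn$ consists of the strictly upper triangular elements, $V$ is the space $V_n$ of isotropic curvatures, and $J_m$ is an odd matrix power of $J$. The $\hat A_{2n}^{(2)}$-KdV hierarchy is case (E2). For the $\hat B_n^{(1)}$-KdV hierarchy the marked vertex is the one added to $B_n$. This is case (E1) if $n\leq2$. If $n\geq3$, then $a_{20}=-1$ and the vertex is not even.
\end{eg}

\section{Scattering data for bounded potentials}\label{sdirect}

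Here we turn the formal series $\hat U$ into a smooth $G$-valued function of $\l\in\C$ that is holomorphic up to a rapidly decreasing error.

Throughout the paper $\cx$ is a set of the form
$$\cx=\{q\in C^\infty(\R,\cb)\mid \sup|q^{(k)}|\leq c_k \text{ for all } k\geq0\},$$
with the topology of $C^\infty$ convergence on compact sets. It is compact and invariant under the translations $q^y=q(\cdot+y)$. All estimates are uniform in $q\in\cx$ and $x\in\R$.

A ray from the origin of the $\l$-plane is \emph{critical} if $\ad J(\l)$ has a non-zero purely imaginary eigenvalue on it, that is, if $\Re\a(z\Lambda)=0$ for some root $\a$. There are finitely many critical rays. Let $\theta(\l)$ be the angular distance from $\l$ to their union, and for large $R$ let
$$\Omega=\{\l\mid |\l|>R,\ \theta(\l)>|z|^{-m}\}.$$
Around the critical rays $\ell$ choose disjoint closed sectors $\Sigma_\ell$ defined by $\theta\leq\theta_0$. Let $\fl_\ell$ be the sum of $\fa$ and the root spaces with $\Re\a(z\Lambda)=0$ on $\ell$. It is the centralizer of an element $H_\ell\in\fa$, namely the real part of $z\Lambda$, at a point of $\ell$, with respect to the real span of the coroots.

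In the estimates of this section we conjugate by $z^\rho$ and drop the sign $\natural$. This costs a fixed power of $|\l|$, so it does not affect rapid decrease or asymptotic expansions to all orders. Let $U_p$ and $\Theta_p$ be obtained from $\hat U$ and $\hat\Theta$ by truncating $\hat Y$ and $\hat\Theta$ after degree $-p$.

\begin{lem}\label{block}
Let $(D,\fl)$ be $(\Omega,\fa)$ or $(\Sigma_\ell,\fl_\ell)$, let $\fm=\fl^\perp$, and let $p\geq m$. For large $\l\in D$ there is an $\fm$-valued $Y=O(|z|^{m-1-p})$ such that $\ti U=U_pe^Y$ satisfies
$$\ti U^{-1}L_q\ti U=\p_x+z\Lambda+\Theta_p+\ti P,\qquad \ti P\in\fl,\quad \ti P=O(|z|^{-p}).$$
It is holomorphic in $\l$, of class $C^1$ in $x$, and continuous in $(q,x,\l)$.
\end{lem}

\begin{proof}
By \eqref{formal}, $U_p^{-1}L_qU_p=\p_x+z\Lambda+\Theta_p+P$ with $P=O(|z|^{-p})$. Put $\nabla Y=Y_x+[z\Lambda+\Theta_p,Y]$ and $\phi(s)=(1-e^{-s})/s$. Conjugation by $e^Y$ replaces $P$ by
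$$\ti P=\phi(\ad Y)\nabla Y+e^{-Y}Pe^Y.$$
Since $\nabla Y\in\fm$, for small $Y$ the condition $\ti P\in\fl$ can be solved for $\nabla Y$. It takes the form $\nabla Y=\mathcal F(Y)P$, where the linear map $\mathcal F(Y):\fg\to\fm$ is analytic in $Y$.

Let $\a$ be a root occurring in $\fm$. On $D$ we have $|\Re\a(z\Lambda)|\geq 2\mu$, where $\mu=c|z|^{1-m}$ and $c>0$. Lemma \ref{disp} gives $|\Re\a(\Theta_p)|=O(|z|^{-2})|\Re\a(z\Lambda)|$. So for large $\l$ the function $\Re\a(z\Lambda+\Theta_p)$ of $x$ has constant sign and modulus at least $\mu$. Integrating each root component from $+\infty$ or from $-\infty$, we invert $\nabla$ on bounded continuous $\fm$-valued functions, and
\begin{equation}\label{green}
|\nabla^{-1}f(x)|\leq {\rm const}\int e^{-\mu|x-x'|}|f(x')|\rd x'.
\end{equation}
On a fixed small ball, the map $Y\mapsto\nabla^{-1}(\mathcal F(Y)P)$ has size and Lipschitz constant $O(|z|^{m-1-p})$. So it has a fixed point. The iterates are holomorphic in $\l$, they are continuous in $(q,x,\l)$ by dominated convergence, and they converge uniformly.
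\end{proof}

\begin{prop}\label{diag}
If $R$ is large, each $q\in\cx$ determines a map $U=U[q]:\R\times\Omega\to G$ with the following properties.
\begin{enumerate}
\item[(i)] $U$ is the exponential of a small element of $\fa^\perp$, and $U^{-1}L_qU-\p_x$ is $\fa$-valued.
\item[(ii)] The bounded solutions $X:\R\to\fg$ of $[L_q,X]=0$ are the $UHU^{-1}$ with $H\in\fa$ constant.
\item[(iii)] Let $H$ be $\Lambda$ or $H_\ell$. If $U'(x)\in G$ is uniformly close to $\I$ and $U'^{-1}L_qU'-\p_x$ commutes with $H$, then $U^{-1}U'$ commutes with $H$.
\item[(iv)] $U$ is holomorphic in $\l$, continuous in $(q,x,\l)$, and asymptotic to $\hat U$ as $\l\to\infty$ in $\Omega$. It satisfies the reality conditions, and $U[q^y](x,\l)=U[q](x+y,\l)$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{block} with $\fl=\fa$ and $p=m$, and factor $\ti U$ as $U$ times an element of $\exp\fa$ near $\I$. This gives (i). Since $\ti P=o(\mu)$, each non-zero root component of $\ti U^{-1}X\ti U$ grows exponentially at one end of $\R$, while the $\fa$-component is constant. This gives (ii).

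In (iii), $U'HU'^{-1}$ is a bounded solution. So $\Ad(U^{-1}U')H$ lies in $\fa$ and is close to $H$. Only finitely many elements of $\fa$ are conjugate to $H$, so it equals $H$.

By (iii), property (i) determines $U$. Hence, once the conjugation by $z^\rho$ is undone, $U$ does not depend on the branch of $\log \l$, and it has the stated symmetries. For the same reason every $p\geq m$ gives the same $U$ for large $\l$. So $U=U_p+O(|z|^{m-1-p})$ for all $p$.
\end{proof}

Write $\xi=xJ+tJ_m$ and $\db=\p/\p\bar\l$.

\begin{defn}
A bounded smooth map $W:\C\to G$ satisfying the reality conditions is \emph{admissible} if
$$A_{x,t}=e^{-\xi}\,(W^{-1}\db W)\,e^{\xi}$$
decreases faster than any power of $|\l|$, locally uniformly in $(x,t)$. A family $W[q]$, $q\in\cx$, is \emph{continuous} if these bounds are uniform in $q$, and $W$ and $\db W$ are continuous in $(q,\l)$.
\end{defn}

The derivatives of $A_{x,t}$ in $x$ and $t$ then decrease rapidly too. Fix a smooth $\chi:[0,\infty)\to[0,1]$ that is $0$ on $[0,2]$ and $1$ on $[3,\infty)$.

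\begin{thm}\label{data}
There is a continuous family of admissible maps $W[q]$, $q\in\cx$, such that $W[q]=U[q](0,\cdot)$ far out on each non-critical ray. Given a Schwartz function $q\in\cx$, the family can be chosen so that $A_{x,t}[q^y](\l)$ decreases rapidly in $(y,\l)$, locally uniformly in $(x,t)$.
\end{thm}

\begin{proof}
Apply Lemma \ref{block} on $\Sigma_\ell$ with $p=m$. Factor $\ti U$ as $U_\ell\in\exp\fm$ times an element of $\exp\fl_\ell$, both near $\I$. By Proposition \ref{diag}(iii),
$$U=U_\ell\, e^{Z}\quad\text{on }\Omega\cap\Sigma_\ell,\qquad Z\in\fl_\ell .$$
From now on evaluate these functions at $x=0$. Both $U_\ell$ and $Z$ are analytic functions of $U$. So they have asymptotic expansions on $\Omega\cap\Sigma_\ell$, which are the same on the two sides of $\ell$. Since $U_\ell$ is bounded and holomorphic for all large $\l\in\Sigma_\ell$, its expansion holds in the whole sector by the Phragm\'en--Lindel\"of theorem.

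Write $Z\sim\sum_{j\geq1}Z_jz^{-j}$. The $Z_j\in\fl_\ell$ are polynomials in the jet of $q$ at $0$, without constant term. Choose $R_j\to\infty$ with $R_j\geq\sup_\cx|Z_j|$ for all $\ell$, and put
$$Z^\sharp=\sum_j\chi(|z|/R_j)Z_jz^{-j},\qquad Z'=Z^\sharp+\chi(|z|^m\theta(\l))\,(Z-Z^\sharp).$$
The functions $Z-Z^\sharp$ and $\db Z^\sharp$ decrease rapidly, and the derivatives of the last cut-off grow polynomially. So $\db Z'$ decreases rapidly.

For large $\l$ define $\ti W=U_\ell e^{Z'}$ in the sectors $\Sigma_\ell$ and $\ti W=U$ elsewhere. Outside the cusps $\theta\leq3|z|^{-m}$ we have $\ti W=U$, which is holomorphic. Inside the cusp around $\ell$, the function $\ti W^{-1}\db\ti W=\phi(\ad Z')\db Z'$ lies in $\fl_\ell$ and decreases rapidly. There the roots of $\fl_\ell$ satisfy $\Re\a(z\Lambda)=O(|z|^{1-m})$. By Lemma \ref{disp}, $\Re\a(\xi)$ is bounded. Hence conjugation by $e^{\xi}$ preserves the rapid decrease.

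Now undo the conjugation by $z^\rho$. The map $\ti W$ satisfies the reality conditions, because the cut-offs depend only on $|\l|$ and $\theta$. It is asymptotic to $\hat U(0)$ in all directions, so it tends to some $n_0\in N$. For large $R'$ the map
$$W=n_0\exp\big(\chi(|\l|/R')\log(n_0^{-1}\ti W)\big)$$
has the required properties.

Finally let $q$ be Schwartz. In Lemma \ref{block}, $P$ decreases rapidly in $x$. By \eqref{green}, for each $k$ there is $k'$ with $Y(y)=O((1+|y|)^{-k}|z|^{k'})$. If we also require $R_j\geq\sup_y(1+|y|)^j|Z_j[q^y]|$, then bounds of this form hold for $U-\I$, $U_\ell-\I$, $Z$, $Z^\sharp$ and $\db Z^\sharp$ computed for $q^y$. So they hold for $A_{x,t}[q^y]$. Taking the geometric mean with the uniform bounds in $\l$ gives the last statement.
\end{proof}

\section{Frames from scattering data}\label{sinverse}

We now recover a solution of \eqref{flow} from an admissible $W$. Put $\Phi=We^{\xi}$, so that $\db\Phi=\Phi A_{x,t}$.

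\begin{defn}
A point $(x,t)$ is \emph{regular} for $W$ if there is an entire map $E:\C\to G$ of finite order such that $M=E^{-1}\Phi$ tends to $\I$ along each non-critical ray. We call $E$ the \emph{frame} at $(x,t)$.
\end{defn}

By Phragm\'en--Lindel\"of, an entire function of finite order that is bounded on each non-critical ray is constant. So the frame is unique, and hence $E$ and $M$ satisfy the reality conditions.

\begin{rem}\label{change}
Suppose $\Phi$ is replaced, far out on the non-critical rays, by $P\Phi e^s$, where $P:\C\to G$ is entire of finite order and $s$ is asymptotic to a negative series. Then $e^s$ tends to some $n_0\in N$. So regularity is unchanged, and $E$ is replaced by $PEn_0$.
\end{rem}

Let $C_0$ be the Banach space of continuous row vectors $f:\C\to\C^r$ vanishing at infinity. With $\rd^2\zeta$ the area measure, set
$$\cc f(\l)=\frac1\pi\int_\C\frac{f(\zeta)}{\l-\zeta}\rd^2\zeta,\qquad K_{x,t}f=\cc(fA_{x,t}).$$
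The operator $K_{x,t}$ maps the unit ball of $C_0$ to an equicontinuous set of functions that are uniformly $O(1/|\l|)$. So it is compact. It depends smoothly on $(x,t)$ in operator norm. Since $\db\cc f=f$, Liouville's theorem gives, for $f\in C_0$,
\begin{equation}\label{ker}
f=K_{x,t}f\iff\db f=fA_{x,t}\iff f\Phi^{-1}\text{ is entire}.
\end{equation}
For rapidly decreasing $f$, expanding the Cauchy kernel gives
\begin{equation}\label{expand}
\cc f\sim\sum_{k\geq1}\frac{\l^{-k}}{\pi}\int\zeta^{k-1}f(\zeta)\rd^2\zeta .
\end{equation}

\begin{thm}\label{inverse}
Let $W$ be admissible.
\begin{enumerate}
\item[(i)] A point $(x,t)$ is regular if and only if $\I-K_{x,t}$ is invertible.
\item[(ii)] The regular set is open. On it $M$ is smooth in $(x,t)$ and has an asymptotic expansion $\hat M=\I+\sum_{k\geq 1} M_k\l^{-k}$, which can be differentiated in $(x,t)$. For a continuous family the set of regular $(q,x,t)$ is open, and $E$, $M$, $M_k$ and their $(x,t)$-derivatives are continuous on it.
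\item[(iii)] The function $q'=[M_1,\b]$ takes values in $\cb$, and
$$E^{-1}E_x=J+q',\qquad E^{-1}E_t=(\hat MJ_m\hat M^{-1})_+ .$$
The $V$-valued function $u^W$ for which $L_{u^W}$ is $N$-conjugate to $L_{q'}$ satisfies \eqref{flow} on the regular set.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose $(x,t)$ is regular and $f=K_{x,t}f$. Then $fM^{-1}=f\Phi^{-1}E$ is entire of finite order and tends to $0$ on the non-critical rays. So $f=0$, and $\I-K_{x,t}$ is invertible by the Fredholm alternative.

Conversely, suppose $\I-K_{x,t}$ is invertible, and define row by row
\begin{equation}\label{M}
M=\I+(\I-K_{x,t})^{-1}\cc A_{x,t}.
\end{equation}
Then $M=\I+\cc(MA_{x,t})$. So $\db M=MA_{x,t}$ and $M\to\I$. As $A_{x,t}$ is traceless, $\det M$ is entire and equals $1$. Let $\Pi$ be the $G$-invariant orthogonal projection of $gl(r,\C)$ onto $\fg$ for the trace form. Then $\Ad(M)\Pi\Ad(M)^{-1}$ is entire, so it equals $\Pi$. Thus $M$ lies in the identity component of the normalizer of $\fg$ in $SL(r,\C)$, which is $G$ by Schur's lemma. So $E=\Phi M^{-1}$ is a frame. This proves (i), and (ii) follows from \eqref{M} and \eqref{expand}.

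The functions
$$E^{-1}E_x=MJM^{-1}-M_xM^{-1},\qquad E^{-1}E_t=MJ_mM^{-1}-M_tM^{-1}$$
are entire and grow polynomially. So they equal the polynomial parts of their expansions. By the reality conditions $\log\hat M$ is a negative series. Hence $q'=[\l^{-1}M_1,e_0]$ is a constant loop with components of degree $\leq0$, and so it lies in $\cb$. By \eqref{Rm}, $E^{-1}E_t=R_m(q')_+$. Let $\Delta$ be $N$-valued with $\Delta L_{q'}\Delta^{-1}=L_u$, where $u=u^W$. Then $F=E\Delta^{-1}$ satisfies $F^{-1}F_x=J+u$ and $F^{-1}F_t=R_m(u)_+-\Delta_t\Delta^{-1}$. The compatibility condition says that $[L_u,F^{-1}F_t]=u_t\in V$. So $F^{-1}F_t=B(u)$.
\end{proof}

The next criterion involves only bounded values of $\l$.

\begin{prop}\label{crit}
Let regular points $(x_k,t_k)$ with frames $E_k$ converge to $(x,t)$. If the functions $E_k(\l)E_k(\mu)^{-1}$ are uniformly bounded on each compact subset of $\C^2$, then $(x,t)$ is regular.
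\end{prop}

\begin{proof}
Suppose not, and put $K=K_{x,t}$. The range of $\I-K$ is a proper closed subspace of $C_0$. Choose a smooth compactly supported $\psi$ outside it, and let $f_k=(\I-K_{x_k,t_k})^{-1}\psi$. Along a bounded subsequence we would have $(\I-K)f_k\to\psi$, which is impossible. So $\|f_k\|\to\infty$. As $K$ is compact, a subsequence of $f_k/\|f_k\|$ converges uniformly to a function of norm one.

On the other hand, with $M$ and $\Phi$ taken at $(x_k,t_k)$,
$$f_k(\l)=\frac1\pi\int\frac{\db\psi(\zeta)\,M(\zeta)^{-1}M(\l)}{\l-\zeta}\rd^2\zeta,$$
because both sides lie in $C_0$ and solve $\db f=fA_{x_k,t_k}+\db\psi$. Here $M(\zeta)^{-1}M(\l)=\Phi(\zeta)^{-1}E_k(\zeta)E_k(\l)^{-1}\Phi(\l)$. So $f_k(\l)$ is bounded for each $\l$, and the limit is zero. This is a contradiction.
\end{proof}

\section{The local Cauchy problem}\label{slocal}

In this section we show that the two constructions are inverse to each other, and deduce result (a).

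\begin{prop}\label{back}\
\begin{enumerate}
\item[(i)] Let $u$ be a solution on a compact interval $I\ni0$. Let $F$ solve $F^{-1}F_x=J+u$, $F^{-1}F_t=B(u)$, $F(0,0)=\I$. Then all points of $\R\times I$ are regular for $W=W[u(\cdot,0)]$, the frame is $E=Fn$ with $n(x,t)\in N$, and $u^W=u$.
\item[(ii)] Let $q\in\cx$, and let $F$ solve $F^{-1}F_x=J+q$, $F(0)=\I$. Then all points $(x,0)$ are regular for $W[q]$, with frame $F(x)n(x)$, $n(x)\in N$.
\item[(iii)] The point $(x+y,t)$ is regular for $W[q]$ if and only if $(x,t)$ is regular for $W[q^y]$, and then $u^{W[q]}(x+y,t)=u^{W[q^y]}(x,t)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The map $F$ is entire of finite order in $\l$. Take $\cx$ containing all $u(\cdot,t)$, and take $\l$ far out on a non-critical ray. Put $U(x,t)=U[u(\cdot,t)](x,\l)$, $U_0=U(0,0)$, and $X=\Ad(F^{-1}U_0)J$. Then
\begin{equation}\label{X}
X_x=[X,J+u],\qquad X_t=[X,B(u)].
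\end{equation}
At $t=0$ the first equation gives $X=UJU^{-1}$, which is bounded in $x$. By the second equation $X$ is bounded in $x$ for each $t$. By Proposition \ref{diag}(ii), $U^{-1}XU$ commutes with $J$. It is conjugate to $J$ and continuous in $t$, so it equals $J$.

The map $Y\mapsto e^Y\Lambda e^{-Y}$ is a local biholomorphism from $\fa^\perp$ to the orbit of $\Lambda$. So $U^\natural$ is an analytic function of $X^\natural/z$, and $U$ is smooth in $(x,t)$. By \eqref{X}, $U_x$ and $U_t$ have asymptotic expansions, uniformly in $(x,t)$. Integration shows that these are $\hat U_x$ and $\hat U_t$.

The map $D=U_0^{-1}FU$ commutes with $J$, $D(0,0)=\I$, and
$$D^{-1}D_x=U^{-1}(J+u)U+U^{-1}U_x,\qquad D^{-1}D_t=U^{-1}B(u)U+U^{-1}U_t .$$
Since $B(u)-R_m(u)$ is a negative series, these are asymptotic to $J$ and $J_m$ plus negative series. The centralizer of $J(\l)$ is abelian. So $D=e^{\xi+s}$, where $s$ commutes with $J$ and is asymptotic to a negative series. Therefore
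\begin{equation}\label{key}
F^{-1}U_0\,e^{\xi}=U e^{-s}.
\end{equation}
The right side has a limit $n(x,t)\in N$, the same on all non-critical rays. So $E=Fn$ is the frame, and $u^W=u$.

(ii) This is the same argument without the variable $t$.

(iii) At $t=0$, formula \eqref{key} says that $W[q]e^{yJ}=F(y)W[q^y]e^{-s}$ far out on the non-critical rays. Since $s$ commutes with $\xi$, Remark \ref{change} applies.
\end{proof}

\begin{thm}\label{local} {\bf [Local Cauchy problem]}

For each $\cx$ there is $T>0$ such that every $V$-valued $u_0\in\cx$ is the initial value of a solution on $[-T,T]$. Moreover, if $u$ is a solution on a compact interval $I\ni0$ with initial value $u_0$, then:
\begin{enumerate}
\item[(i)] It is the only solution on $I$ with this initial value.
\item[(ii)] All data near $u_0$ in $C_b^\infty$ have solutions on $I$, and the solution map is continuous into $C(I,C_b^\infty)$.
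\item[(iii)] If $u_0$ is periodic, almost periodic, or Schwartz, then so is each $u(\cdot,t)$.
\end{enumerate}
If a maximal solution ends at a finite time, then some $\sup_x|\p_x^ku|$ is unbounded near that time.
\end{thm}

\begin{proof}
Let $\mathcal R\subset\cx\times\R^2$ be the open set of regular triples. It contains the compact set $\cx\times\{(0,0)\}$, so it contains some $\cx\times\{0\}\times[-T,T]$. By Proposition \ref{back}(iii) it contains $\cx\times\R\times[-T,T]$. By Theorem \ref{inverse} and Proposition \ref{back}(ii), $u=u^{W[u_0]}$ satisfies \eqref{flow} and has initial value $u_0$. Furthermore
\begin{equation}\label{hull}
\p_x^ku(y,t)=\Psi_k(u_0^y,t),\qquad\text{where }\Psi_k(q,t)=\p_x^ku^{W[q]}(0,t).
\end{equation}
The function $\Psi_k$ is continuous on the compact set $\cx\times[-T,T]$, so $\p_x^ku$ is bounded. This proves existence, and the last statement follows because $T$ depends only on $\cx$. Statement (i) is Proposition \ref{back}(i).

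Let a sequence of data converge to $u_0$ in $C_b^\infty$, and choose $\cx$ containing it. Let $\mathcal H$ be the closure in $\cx$ of the translates of $u_0$. Taking limits of translates of $u$ shows that each element of $\mathcal H$ has a solution on $I$. So $\mathcal H'\times\{0\}\times I\subset\mathcal R$ for a compact neighborhood $\mathcal H'$ of $\mathcal H$. All translates of the late terms of the sequence lie in $\mathcal H'$. Now (ii) follows from \eqref{hull} and the uniform continuity of $\Psi_k$ on $\mathcal H'\times I$.

Periodicity is preserved by (i). A function in $C_b^\infty$ is almost periodic when its translates are precompact in $C_b^\infty$, and this is preserved by \eqref{hull} and uniform continuity. Finally let $u_0$ be Schwartz. We have $M_1=\frac1\pi\int MA_{x,t}\rd^2\zeta$, and $M$ and its $x$-derivatives are bounded on $\mathcal H\times\{0\}\times I$. By Theorem \ref{data}, the $x$-derivatives of $M_1[u_0^y]$ at $(0,t)$ decrease rapidly in $y$. Since $u^W$ is a differential polynomial of $M_1$ without constant term, $u(\cdot,t)$ is Schwartz.
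\end{proof}

\section{Global solutions for even vertices}\label{sglobal}

In this section the marked vertex is even, and we prove result (b).

In cases (E1), (E2), (E3) take $G$ to be $Sp(2n,\C)$, $SL(2n+1,\C)$, $SL(2n,\C)$, and put $d=2n$, $2n+1$, $2n-1$ respectively. The conjugation is entrywise. The constant loops form $sp(2n,\R)$, $o(n+1,n)$, $o(n,n)$, the Lie algebra of a real bilinear form with matrix $C$. In the last two cases $\kappa=2$ and $\sigma X=-C^{-1}X^tC$. The principal nilpotent $b$ has one Jordan block of size $d$, and in case (E3) a second block of size one. The long block is generated by an extremal weight vector $\e_1$ killed by $\cn$. The element $\b$ has twice the weight of $\e_1$, so it is a multiple of the rank one matrix $\e_1\e_1^tC$. Take a Jordan basis $\e_1,\ldots,\e_r$, and rescale $\l$ and $C$ by real constants. Then
$$J=\sum_{i=1}^{d-1}\e_{i+1}\e_i^t+\l\,\e_1\e_d^t,\qquad C=\sum_{i=1}^d(-1)^i\e_i\e_{d+1-i}^t\pm\e_r\e_r^t,$$
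where the last term occurs only in case (E3).

Put $\l^*=(-1)^d\l$. In all three cases the reality conditions give
\begin{equation}\label{form}
E(\l^*)^tC\,E(\l)=C,\qquad \Phi(\l)\,C^{-1}\Phi(\l^*)^t=C^{-1}.
\end{equation}

The first lemma is a smooth analogue of the theorem of Segal and Wilson \cite[\S8]{SW} that a tau function does not vanish identically in $x$.

\begin{lem}\label{dense}
Let $W$ be admissible. For each $t$, the set of $x$ such that $(x,t)$ is regular is dense in $\R$.
\end{lem}

\begin{proof}
Otherwise $\ker(\I-K_{x,t})\neq0$ on an interval. Near a point where its dimension is smallest, the dimension is constant. So on a subinterval there is a smooth family $f(x)\neq0$ in the kernel. By \eqref{expand} it has an expansion $\hat f$ in negative powers of $\l$, which can be differentiated in $x$. This expansion is not zero. Indeed, if it were, then \eqref{ker} would put all $\l^kf$, $k\geq0$, in the finite dimensional kernel.

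For row vectors put $\{f,f'\}=f(\l)C^{-1}f'(\l^*)^t$, and let $\mathcal Df=f_x-fJ$. By \eqref{ker}, $f=\psi\Phi$ with $\psi$ entire, and $\mathcal D^jf=(\p_x^j\psi)\Phi$. By \eqref{form}, $\{\mathcal D^jf,f\}=\{\p_x^j\psi,\psi\}$ is entire. It grows polynomially, so
\begin{equation}\label{poly}
\{\mathcal D^j\hat f,\hat f\}\text{ is a polynomial in $\l$ for each $j\geq0$.}
\end{equation}

Define $v_p$, $p\in\Z$, by $v_{kd+d-i}=\l^k\e_i^t$ for $1\leq i\leq d$. Then $v_pJ=v_{p+1}$, and $\{v_{p+1},v_{p'}\}=-\{v_p,v_{p'+1}\}$. The coefficient of $\l^{-1}$ in $\{v_p,v_0\}$ is non-zero only for $p=-1$. So the coefficient of $\l^{-1}$ in $\{v_p,v_{p'}\}$ is $\pm1$ if $p+p'=-1$, and zero otherwise. Write
$$\hat f=\sum_{p\leq-1}c_p(x)v_p+c_*(x,\l)\,\e_r^t,$$
where $c_*=O(\l^{-1})$ is present only in case (E3). The last term is orthogonal to the $v_p$ and is killed by $J$. So it contributes only $O(\l^{-2})$ to \eqref{poly}.

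Suppose some $c_p$ is not identically zero, and take the largest such $p$. For $j=-1-2p$, the coefficient of $\l^{-1}$ in \eqref{poly} is $\pm c_p^2$, a contradiction. So all $c_p$ vanish. Then \eqref{poly} with $j=0$ gives $c_*(\l)c_*(\l^*)=0$. Hence $\hat f=0$, which is again a contradiction.
\end{proof}

\begin{prop}\label{closed}
Let $W$ be admissible and $T>0$. If all points of $\R\times[0,T)$ are regular, then so are all points of $\R\times\{T\}$.
\end{prop}

\begin{proof}
Fix $x_0$. By Lemma \ref{dense} there are $x_1<x_0<x_2$ such that $(x_1,T)$ and $(x_2,T)$ are regular. Put
$$Q(x,t;\l,\mu)=\frac{E(x,t,\l)E(x,t,\mu)^{-1}-\I}{\l-\mu},\qquad\varphi=E\e_1 .$$
The function $Q$ is entire in $(\l,\mu)$. For $x=x_1$ and $x=x_2$ it is bounded on compact subsets of $\C^2$, uniformly in $t\in[0,T]$.

Let $t<T$. By Theorem \ref{inverse}(iii), $Q_x=E(\l)\e_1\e_d^tE(\mu)^{-1}$. Since $\e_d^tC^{-1}=\pm\e_1^t$, \eqref{form} turns this into
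\begin{equation}\label{lagrange}
Q_x=\pm\,\varphi(\l)\varphi(\mu^*)^tC.
\end{equation}
Take $\mu=\bar\l^*$, so that $\varphi(\mu^*)=\overline{\varphi(\l)}$. Multiply by $C^{-1}$, take the trace, and integrate:
$$\int_{x_1}^{x_2}|\varphi(x,t,\l)|^2\rd x=\pm\tr\big(Q(x,t;\l,\bar\l^*)C^{-1}\big)\Big|_{x=x_1}^{x=x_2}.$$
So this integral is locally bounded in $\l$, uniformly for $t<T$. Now integrate \eqref{lagrange} from $x_1$ to $x_0$ for arbitrary $\l,\mu$, and use the Cauchy--Schwarz inequality. We find that $Q(x_0,t;\l,\mu)$ is bounded on compact subsets of $\C^2$, uniformly for $t<T$. By Proposition \ref{crit}, $(x_0,T)$ is regular.
\end{proof}

\begin{thm}\label{global} {\bf [Global existence]}

If the marked vertex is even, then for every $J_m$ and every $u_0\in C_b^\infty(\R,V)$ the solution of \eqref{flow} with initial value $u_0$ exists for all $t\in\R$.
\end{thm}

\begin{proof}
Take $\cx\ni u_0$, and let $\mathcal R$ be the set of regular triples. Let $T>0$ be the supremum of all $T'$ with $\cx\times\R\times[0,T']\subset\mathcal R$. If $T$ is finite, Proposition \ref{closed} gives $\cx\times\{(0,T)\}\subset\mathcal R$. By compactness of $\cx$ and Proposition \ref{back}(iii), $\mathcal R$ then contains $\cx\times\R\times[0,T']$ for some $T'>T$. So $T=\infty$. Negative times are treated by replacing $J_m$ with $-J_m$. By \eqref{hull}, $u^{W[u_0]}$ is a solution on $\R$.
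\end{proof}

\section{B\"acklund transformations and blow-up}\label{sblow}

In this section the marked vertex is not even. We build a singular solution by a B\"acklund transformation with pole at $\l=0$. We then show that the singularity survives when the initial data are changed far away.

Choose $j$ such that $k=-a_{j0}$ is odd. By the tables we can take $k=1$, except for $D_4^{(3)}$ with the long root marked, where $k=3$. Let $(\,,)$ be the invariant form given by the constant term of the Killing form, scaled so that $(e_0,f_0)=1$. Put $g_j=e^{e_j}e^{-f_j}e^{e_j}$ and
$$e_\d=\Ad(g_j)e_0=\tfrac1{k!}(\ad e_j)^ke_0,\qquad f_\d=\Ad(g_j)f_0=\pm\tfrac1{k!}(\ad f_j)^kf_0 .$$
These are root vectors for $\pm\d$, where $\d=\a_0+k\a_j$, and $(e_\d,f_\d)=1$.

\begin{lem}\label{BT}
Let $E:\C\to G$ be entire and satisfy the reality conditions. Let $c\in\R$, and put
\begin{equation}\label{tau}
\nu=cf_\d,\qquad\tau=1+(\l E_\l E^{-1},\nu).
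\end{equation}
If $\tau\neq0$, then $e^{\nu}Ee^{-\ti\nu}$ is entire, where $\ti\nu=\tau^{-1}\Ad(E|_{\l=0})^{-1}\nu$.
\end{lem}

\begin{proof}
Only $\l=0$ is in question. After multiplying $E$ on the right by a constant and conjugating by $g_j$, we may assume $E(0)=\I$ and $\nu=cf_0$. Near $\l=0$ write $E=e^Xe^{ae_0}$, where the power series $X$ involves only positive roots other than $\a_0$. Then $\tau=1+ca$. The span of those root spaces is stable under $\ad f_0$, so $e^\nu e^Xe^{-\nu}$ is holomorphic at $0$. The remaining factor $e^{\nu}e^{ae_0}e^{-\nu/\tau}$ is computed in the $SL(2)$ generated by $e_0,f_0$:
$$\begin{pmatrix}1&0\\c&1\end{pmatrix}\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-c/\tau&1\end{pmatrix}=\begin{pmatrix}1/\tau&a\\0&\tau\end{pmatrix}.$$
It involves only $\a_0^\vee$ and $e_0$, so it is entire.
\end{proof}

The next lemma says that the flow actually moves $\tau$. The action of the $f_i$ on jets used in its proof is that of Feigin and Frenkel \cite{FF}.

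\begin{lem}\label{moves}
If $m\geq2$, there is $v\in C_c^\infty(\R,\ct)$ with $(R_m(v)(0),f_\d)\neq0$. If $m$ is odd, both signs occur.
\end{lem}

\begin{proof}
Let $v$ be a $\ct$-valued germ at $x=0$, and let $w$ solve $w_x=\a_i(v)w-w^2$ with $w(0)$ arbitrary. Then $e^{wf_i}L_ve^{-wf_i}=L_{v-w\a_i^\vee}$. By \eqref{Rm}, the set of all values $R_m(v)(0)$ is therefore invariant under each group $\exp(\R f_i)$, $0\leq i\leq n$. It contains $J_m$. Let $\hat\cn$ be the algebra generated by $f_0,\ldots,f_n$, and let $\mathcal I$ be its ideal generated by $f_\d$. If the first claim fails, then $J_m\perp\mathcal I$. As $\mathcal I$ is graded by roots, each root component $X_\mu$ of $J_m$ is orthogonal to $\mathcal I$. We show that this is impossible.

\emph{Case 1: $k=1$ and the diagram is a tree.} Removing the edge between $0$ and $j$ splits the diagram into two parts. Generators from different parts commute in $\hat\cn/\mathcal I$. So if $X_\mu\neq0$, the support of $\mu$ lies in one part. Fix a part that occurs, and let $S$ be the union of the supports that lie in it. Choose a vertex $i\notin S$ adjacent to one of these supports, say that of $\mu$. Then $[f_i,X_\mu]=0$ and $\mu(\a_i^\vee)<0$, so $[e_i,X_\mu]\neq0$. In $[J,J_m]=0$ this term must be cancelled by terms $[e_{i'},X_{\mu'}]$ with $i'\neq i$ and $\mu'=\mu+\a_i-\a_{i'}$. As $m\geq2$, the support of such a $\mu'$ meets $S$, so it is contained in $S$. But it contains $i$, a contradiction.

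\emph{Case 2: $A_n^{(1)}$, $n\geq2$.} Here $n+1$ does not divide $m$, and $J_m$ is a multiple of the matrix power $J^m$ in the standard representation. It has a non-zero component for every root of height $m$, and these root spaces are one dimensional. Number the vertices cyclically with $j=1$, and read indices modulo $n+1$. Then $[\cdots[[f_0,f_1],f_2],\ldots,f_{m-1}]$ is a matrix unit times a power of $\l$, up to sign. It is a root vector of degree $-m$ lying in $\mathcal I$, a contradiction.

\emph{Case 3: $D_4^{(3)}$, $k=3$.} The degrees occurring in $\cs$ are $\equiv\pm1\pmod 6$, so $m\geq5$. In $\hat\cn/\mathcal I$ the generators satisfy the Serre relations of $C_3$. That root system has one root of height $5$ and none higher. So $m=5$ and $J_5$ is a root vector. The null root has height $4$, so this root is real and $J_5(1)$ is nilpotent. This contradicts $0\neq J_5(1)\in\fa$.

Every germ extends to a compactly supported function, so the first claim holds. The differential polynomial $(R_m(v),f_\d)$ is homogeneous of weight $m-k-1$ when $v^{(i)}$ has weight $i+1$. For odd $m$ it therefore changes sign at $x=0$ under $v(x)\mapsto-v(-x)$.
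\end{proof}

\begin{thm}\label{blowup} {\bf [Blow-up]}

Suppose the marked vertex is not even and $m\geq2$. There are $u^\flat\in C_b^\infty(\R,V)$ and $t_1\neq0$, with $t_1>0$ if $m$ is odd, having the following property. For each $\cx\ni u^\flat$ there is $x_*>0$ such that no $V$-valued $u_0\in\cx$ that agrees with $u^\flat$ on $[-x_*,x_*]$ has a solution on the closed interval between $0$ and $t_1$.

In particular, some smooth compactly supported data and some smooth periodic data give solutions that blow up in finite time.
\end{thm}

\begin{proof}
\emph{Step 1: $\tau$ changes sign.} Take $v$ from Lemma \ref{moves}. Let $E(x,t,\l)$ be the frame of $W[v]$, and define $\tau(x,t)$ by \eqref{tau}. By Proposition \ref{back}(ii), $E(0,0,\cdot)$ is a constant $n_0\in N$, and $\hat M(0,0)=n_0^{-1}\hat U(0)$. We have $(E_\l E^{-1})_t=E(E^{-1}E_t)_\l E^{-1}$. So Theorem \ref{inverse}(iii) gives
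$$\tau(0,0)=1,\qquad\tau_t(0,0)=c\,(R_m(v)(0),f_\d).$$
Choose a small $t_1$ of the appropriate sign and then a large $c>0$. We can arrange that $\tau(0,t_1)<0$, and that the segment $I_1$ from $(0,0)$ to $(0,t_1)$ is regular for $W[v]$. If $m$ is odd, we can take $t_1>0$.

\emph{Step 2: the initial data.} Let $F^{-1}F_x=J+v$, $F(0)=\I$, and $g=F|_{\l=0}$. At $t=0$ the maps $F$ and $E$ give the same $\tau$. Put $\psi=\int_0^xv$ and $y=\int_0^xe^{\a_j(\psi)}$. The span of the vectors $(\ad f_j)^pf_0$ is stable under $\ad e_j$ and is killed by $\ad e_i$ for $i\neq0,j$. Solving $X_x=[X,b+v]$ in this span gives
\begin{equation}\label{Adg}
\Ad(g)^{-1}f_\d=e^{-\ad\psi}\,e^{-y\ad e_j}f_\d .
\end{equation}
Since $(\l F_\l F^{-1})_x=\Ad(F)e_0$, we get $\tau_x=c\,(e_0,\Ad(g)^{-1}f_\d)$. Thus
$$\tau(x,0)=1+c\int_0^xe^{\a_0(\psi)}\,y^k\rd x' .$$
Now $y$ has the sign of $x$ and \emph{$k$ is odd}. So $\tau(x,0)\geq1$. Near $\pm\infty$ the function $\psi$ is constant, $\tau(x,0)$ is a polynomial of degree $k+1$, and \eqref{Adg} is a polynomial of degree at most $k$. Hence $\ti\nu=\tau^{-1}\Ad(g)^{-1}\nu$ has coefficients in $C_b^\infty$.

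By Lemma \ref{BT}, $e^\nu Fe^{-\ti\nu}$ is entire. So $e^{\ti\nu}L_ve^{-\ti\nu}$ contains no negative powers of $\l$. It therefore equals $L_q$ with $q=v+[\ti\nu,e_0]\in C_b^\infty(\R,\cb)$. Define $u^\flat\in C_b^\infty(\R,V)$ and the $N$-valued map $\Delta$ by $L_{u^\flat}=\Delta L_q\Delta^{-1}$.

Apply Proposition \ref{diag}(iii) to $L_{u^\flat}$ and $U'=\Delta e^{\ti\nu}U[v]$, and note that $\ti\nu(0)=\nu$. Far out on the non-critical rays we obtain
\begin{equation}\label{Wflat}
W[u^\flat]=\Delta(0)\,e^{\nu}\,W[v]\,e^s,
\end{equation}
where $s$ commutes with $J$ and is asymptotic to a negative series.

\emph{Step 3: stability.} The maps
$$W'[u_0]=e^{-\chi(|\l|)\nu}\Delta(0)^{-1}W[u_0],\qquad u_0\in\cx,$$
form a continuous admissible family. Denote the associated objects by $E'$, $M'$, $\tau'$, $\ti\nu'$. For $u_0=u^\flat$, \eqref{Wflat} and Remark \ref{change} show that $I_1$ is regular for $W'$ and that $\tau'=\tau$. Use Theorem \ref{inverse}(ii). For all $u_0$ in a neighborhood of $u^\flat$ in $\cx$, the segment $I_1$ is regular for $W'[u_0]$, and $\tau'(0,0)>0>\tau'(0,t_1)$. If $x_*$ is large, this neighborhood contains each $u_0\in\cx$ that agrees with $u^\flat$ on $[-x_*,x_*]$.

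Let $t_0$ be the first zero of $\tau'$ on $I_1$. Before $t_0$, Lemma \ref{BT} shows that the frame of $W[u_0]$ is $\Delta(0)e^\nu E'e^{-\ti\nu'}$. So $M=e^{\ti\nu'}M'$ for large $\l$, and
$$M_1=M_1'+\frac{1}{\tau'}\Ad(E'|_{\l=0})^{-1}(\l\nu).$$
This is unbounded as $t\to t_0$. So $(0,t_0)$ is not regular for $W[u_0]$. By Proposition \ref{back}(i), no solution with initial value $u_0$ reaches the time $t_0$.

Finally, cut off $u^\flat$ outside $[-x_*,x_*]$, and extend periodically if desired. The resulting functions lie in one $\cx$ independent of $x_*$.
\end{proof}

\begin{eg} {\bf The two vertices of $A_2^{(2)}$}

The off-diagonal entries of the Cartan matrix are $-4$ and $-1$. The fifth flow of the even vertex is the Kaup--Kupershmidt equation, so all its solutions with data in $C_b^\infty$ are global. The fifth flow of the other vertex is the Sawada--Kotera equation. It blows up in finite positive time from smooth compactly supported data.
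\end{eg}

\section{The Cauchy problem for isotropic curve flows}\label{scurves}

We return to curves and prove result (d). We need two facts from \cite{TW}. First, each $u\in C^\infty(\R,V_n)$ is the isotropic curvature of the first column $\g$ of any solution $g:\R\to O(n+1,n)$ of $g^{-1}g_x=b+u$, and $g$ is the moving frame of $\g$ \cite[\S2]{TW}. Second, $\g$ solves a flow of B-type or A-type if and only if its curvature satisfies the corresponding equation \eqref{flow} and its moving frame satisfies
\begin{equation}\label{g}
g^{-1}g_x=b+u,\qquad g^{-1}g_t=B(u)|_{\l=0}
\end{equation}
\cite[Theorem 5.4 and its proof]{TW}.

\begin{lem}\label{closing}
Let $u^\flat\in C_b^\infty(\R,V_n)$. There is a set $\cx\ni u^\flat$ that contains, for every $x_*>0$, the curvature $u_0$ of a closed curve in $\cm_{n+1,n}$ with $u_0=u^\flat$ on $[-x_*,x_*]$.
\end{lem}

\begin{proof}
Complete $b$ to a principal $sl_2$-triple with opposite nilpotent $b'\in\cn$. Then $b-b'$ generates a circle subgroup, and it is $N$-conjugate to $b+u_*$ for a constant $u_*\in V_n$. So $e^{p(b+u_*)}=\I$ for some $p>0$.

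Consider the holonomy $g(0)^{-1}g(p)$ of the curvature $u_*+w$, where $w\in C_c^\infty((0,p),V_n)$. Its differential at $w=0$ is $w\mapsto\int_0^p e^{x\ad(b+u_*)}w(x)\rd x$. The image is spanned by the spaces $(\ad(b+u_*))^iV_n$. The spaces $(\ad b)^iV_n$ span $o(n+1,n)$, because $V_n$ is a complement to the image of $\ad b$. Since $\ad b$ raises the degree and $\ad u_*$ lowers it, induction on the degree shows that the differential is onto. So there is a compact finite dimensional family of \emph{blocks} $u_*+w$ whose holonomies cover a neighborhood of $\I$. Every element of the identity component of $O(n+1,n)$ is a product of such holonomies.

Interpolate from $u^\flat$ to $u_*$ on unit intervals on both sides of $[-x_*,x_*]$, using a fixed cut-off. Append finitely many blocks so that the total holonomy is $\I$, and extend periodically. The moving frame is then periodic, so the curve is closed. The bounds on the derivatives of $u_0$ depend neither on $x_*$ nor on the number of blocks.
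\end{proof}

\begin{thm}\label{curves} {\bf [Cauchy problem for isotropic curves]}

Fix an isotropic curve flow of B-type or A-type on $\cm_{n+1,n}$.
\begin{enumerate}
\item[(i)] Each $\g_0\in\cm_{n+1,n}$ with curvature in $C_b^\infty$ is the initial curve of a unique maximal solution whose curvature is bounded in $C_b^\infty$ on compact time intervals. If $\g_0$ is closed, then $\g(\cdot,t)$ is closed with the same period.
\item[(ii)] This solution exists for all $t\in\R$ if the flow is of A-type, or if it is of B-type and $n\leq2$.
\item[(iii)] If $n\geq3$ and $j\geq2$, there is a smooth closed $\g_0$ for which the $(2j-1)$-th flow of B-type has a finite forward existence time. Some $C^k$-norm of the curvature is unbounded near that time.
\end{enumerate}
\end{thm}

\begin{proof}
Solve for the curvature by Theorem \ref{local}. Then solve \eqref{g}, with $g(0,0)$ the moving frame of $\g_0$ at $0$. This gives existence and uniqueness. If $\g_0$ has period $p$, so does $u(\cdot,t)$. Then $g(x+p,t)$ and $g(x,t)$ solve \eqref{g} with the same value at $(0,0)$, so they agree. This proves (i).

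Statement (ii) follows from Example \ref{TWeg} and Theorem \ref{global}. For (iii), the marked vertex is not even and $m=2j-1$ is odd. Apply Theorem \ref{blowup} to the curvatures given by Lemma \ref{closing}, and use the last statement of Theorem \ref{local}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDT} Beals, R., Deift, P., Tomei, C., \emph{Direct and inverse scattering on the line}, Math. Surveys Monogr. \textbf{28}, Amer. Math. Soc., 1988.

\bibitem{DZ} Deift, P., Zhou, X., \emph{Direct and inverse scattering on the line with arbitrary singularities}, Comm. Pure Appl. Math. \textbf{44} (1991), 485--533.

\bibitem{DS} Drinfeld, V.G., Sokolov, V.V., \emph{Lie algebras and equations of Korteweg--de Vries type}, J. Soviet Math. \textbf{30} (1985), 1975--2036.

\bibitem{FF} Feigin, B., Frenkel, E., \emph{Kac--Moody groups and integrability of soliton equations}, Invent. Math. \textbf{120} (1995), 379--408.

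\bibitem{Kac} Kac, V.G., \emph{Infinite dimensional Lie algebras}, third edition, Cambridge Univ. Press, 1990.

\bibitem{KL} Kalantarov, V.K., Ladyzhenskaya, O.A., \emph{The occurrence of collapse for quasilinear equations of parabolic and hyperbolic types}, J. Soviet Math. \textbf{10} (1978), 53--70.

\bibitem{KKL} Klaus, F., Koch, H., Liu, B., \emph{Well-posedness for the KdV hierarchy}, arXiv:2309.12773.

\bibitem{KKZ} Kong, X., Kotani, S., Zhang, S., \emph{Global flows for the KdV hierarchy with initial conditions having no restriction on Schr\"odinger spectra}, arXiv:2611.29422.

\bibitem{Ko} Kotani, S., \emph{Construction of KdV flow: a unified approach}, Peking Math. J. \textbf{6} (2023), 469--558.

\bibitem{SW} Segal, G., Wilson, G., \emph{Loop groups and equations of KdV type}, Publ. Math. IH\'ES \textbf{61} (1985), 5--65.

\bibitem{TU} Terng, C.L., Uhlenbeck, K., \emph{B\"acklund transformations and loop group actions}, Comm. Pure Appl. Math. \textbf{53} (2000), 1--75.

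\bibitem{TW} Terng, C.L., Wu, Z., \emph{Isotropic curve flows on $\R^{n+1,n}$}, arXiv:1608.07628.

\bibitem{WZ} Wang, D.S., Zhu, X., \emph{Long-time asymptotics of the Sawada--Kotera equation and Kaup--Kupershmidt equation on the line}, arXiv:2307.08196.

\bibitem{ZM} Zakharov, V.E., Manakov, S.V., \emph{Construction of higher-dimensional nonlinear integrable systems and of their solutions}, Funct. Anal. Appl. \textbf{19} (1985), 89--101.

\bibitem{Zh} Zhang, S., \emph{Asymptotics of Titchmarsh--Weyl functions near the real axis and an application to the KdV hierarchy}, arXiv:2608.06034.

\end{thebibliography}

\end{document}
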